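\documentclass[11pt,a4paper,leqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,esint,enumerate}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\ave}[1]{\langle #1\rangle}
\newcommand{\OpN}[1]{|#1|_{\operatorname{op}}}
\newcommand{\In}{\operatorname{In}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}

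\title[The Optimal Exponent for the Strong Maximal Operator]{The Optimal Exponent for the Strong Matrix Weighted Maximal Operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the optimal power of the $\calA_p$ characteristic in the $L^p$ estimate of the bi-parameter Christ-Goldberg maximal operator. Up to a logarithmic factor, which cannot be removed, it is the one-parameter power $p'$, half of what iteration gives. This is new also for scalar weights. For the auxiliary operator defined with reducing matrices we find the exact order, logarithm included.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns \emph{quantitative matrix weighted estimates} on a product space $\R^n=\R^{n_1}\times\R^{n_2}$. A \emph{rectangle} is a product of a cube in $\R^{n_1}$ and a cube in $\R^{n_2}$. A \emph{matrix weight} is a measurable function $W$ on $\R^n$ whose values are symmetric positive definite real $d\times d$ matrices. For $p\in(1,\infty)$ we write $W\in\calA_p(\R^{n_1}\times\R^{n_2})$ if
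$$
[W]:=\sup_R\Big(\fint_R\Big(\fint_R\OpN{W(z)W(z')^{-1}}^{p'}\ud z'\Big)^{p/p'}\ud z\Big)^{1/p}<\infty,
$$
where $R$ runs over rectangles. The \emph{strong Christ-Goldberg maximal function} of $f\colon\R^n\to\R^d$ is
$$
M_W^sf(z):=\sup_{R\owns z}\fint_R|W(z)W(z')^{-1}f(z')|\ud z'.
$$
When $d=1$ and $w=W^p$, we have $[W]^p=[w]_{A_p}$, and the norm of $M_W^s$ on $L^p$ equals the norm of the strong maximal operator on $L^p(w)$.

The one-parameter operator comes from Christ, Goldberg \cite{CG} and Goldberg \cite{Goldberg}. Its norm is at most a constant times the power $p'$ of the characteristic. This is due to Buckley \cite{Buckley} for $d=1$ and to Isralowitz, Moen \cite{IM} in general, and the power is optimal. By iterating the convex set-valued maximal operator of Bownik, Cruz-Uribe \cite{BC}, Vuorinen \cite{Vuorinen} proved that
\begin{equation}\label{eq:V}
\|M_W^sf\|_{L^p(\R^n)}\le C(n,d,p)[W]^{2p'}\|f\|_{L^p(\R^n;\R^d)}.
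\end{equation}
He noted that the best exponent was unknown even for $d=1$; see also Luque, P\'erez, Rela \cite[Section 5]{LPR}.

Two recent papers address the scalar case in the plane. Lerner \cite{Lerner} showed for $p=2$ that the norm can be as large as $[w]_{A_2}(\log[w]_{A_2})^{1/2}$, so that Buckley's estimate fails. Ombrosi, Rey \cite{OR} lowered the exponent in \eqref{eq:V} to $2p'-\frac1{2(p-1)}$, which for $p=2$ means $[w]_{A_2}^{7/4}$. We know of no improvement of \eqref{eq:V} for $d\ge2$. Our main result shows that the second parameter costs only a logarithmic factor.

\begin{thm}\label{thm:main}
Let $p\in(1,\infty)$ and $W\in\calA_p(\R^{n_1}\times\R^{n_2})$. Then
$$
\|M_W^sf\|_{L^p(\R^n)}\le C(n,d,p)\,[W]^{p'}\big(\log(e+[W])\big)^{1+11/p}\,\|f\|_{L^p(\R^n;\R^d)}.
$$
\end{thm}

There is also an auxiliary operator, whose boundedness was proved in Domelevo, Kakaroumpas, Petermichl, Soler i Gibert \cite[Proposition 4.1]{DKPS}. Let $\calW_R$ be a \emph{reducing operator}, that is, a symmetric positive definite matrix with $|\calW_R\eta|\sim_d(\fint_R|W\eta|^p)^{1/p}$ for $\eta\in\R^d$. Put
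$$
\widetilde M_W^sf(z):=\sup_{R\owns z}\fint_R|\calW_RW(z')^{-1}f(z')|\ud z'.
$$

\begin{thm}\label{thm:aux}
Let $p\in(1,\infty)$ and $W\in\calA_p(\R^{n_1}\times\R^{n_2})$. Then
$$
\|\widetilde M_W^sf\|_{L^p(\R^n)}\le C(n,d,p)\,[W]^{p'}\big(\log(e+[W])\big)^{1/p}\,\|f\|_{L^p(\R^n;\R^d)}.
$$
\end{thm}

The next result extends Lerner's lower bound to all exponents.

\begin{thm}\label{thm:lower}
Let $p\in(1,\infty)$. For every sufficiently large $t$ there is a matrix weight $W$, a scalar function times the identity, such that $[W]\le t$ and the $L^p$ norms of both $M_W^s$ and $\widetilde M_W^s$ are at least $c(n,d,p)\,t^{p'}(\log t)^{1/p}$.
\end{thm}

Thus Theorem \ref{thm:aux} is sharp. For $M_W^s$ the estimate \eqref{eq:V} holds with every exponent larger than $p'$ and fails with $p'$. We do not determine the exact power of the logarithm for $M_W^s$; it lies between $1/p$ and $1+11/p$. For more than two parameters we improve the scalar bounds of \cite{OR} in Corollary \ref{cor:k}, but we do not find the optimal exponent.

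The proof has two parts. Proposition \ref{prop:H} is an $L^1$ estimate for truncated averages. It comes from counting the rectangles of a sparse family through a given point. At a typical point, the depth of the family in the first variable times its depth in the second is essentially at most $[W]^{p'}$, and the logarithm is produced by the area under this hyperbola. The hyperbola already appears in Lerner's example. The closest earlier idea for upper bounds is the observation in \cite{OR} that the pairwise intersections of a suitable antichain of rectangles are sparse.

The rectangles that linearise $M_W^s$ need not form a sparse family, and sparse domination fails for the strong maximal operator by Barron, Conde-Alonso, Ou, Rey \cite{BCOR}. The second part, Proposition \ref{prop:pack}, serves as a substitute. A supermartingale argument shows that if the rectangles overlap heavily, then $|f|^p$ concentrates on subrectangles which do satisfy a packing condition. We use \eqref{eq:V} only to discard error terms, for which any polynomial bound is enough.

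\section{Definitions and Background}

The constants $c,C$ and those implicit in $\lesssim$ depend only on $n_1,n_2,d,p$. They may change from line to line, while $C_1,C_2$ stay fixed within a proof. We write $z=(x,y)\in\R^{n_1}\times\R^{n_2}$, $|U|$ for Lebesgue measure, $\ave{h}_R=\fint_Rh$ and $\sigma(U)=\int_U\sigma$.

\subsection{Dyadic rectangles}

Every cube of $\R^{n_i}$ lies in a cube of comparable size from one of $3^{n_i}$ dyadic lattices. For the upper bounds we may therefore fix one lattice in each factor, and until Section \ref{sec:lower} all cubes and rectangles are dyadic. The letter $I$ denotes cubes in $\R^{n_1}$, the letters $J,K$ denote cubes in $\R^{n_2}$, and $\widehat K$ is the parent of $K$. The dyadic strong maximal operator $M$ is bounded on $L^q$ for $q>1$. In particular,
\begin{equation}\label{eq:halo}
|\{M1_U\ge t\}|\lesssim t^{-2}|U|.
\end{equation}

An \emph{antichain} is a family of rectangles none of which contains another. If $I\times J$ and $I'\times J'$ are distinct intersecting members of an antichain, then either $I\subsetneq I'$ and $J'\subsetneq J$, or the reverse inclusions hold. In the first case we say that $I'\times J'$ is the \emph{wider} one. The members containing a given point are thus totally ordered by width.

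Both parts of the next lemma are standard. The second is a Solyanik estimate, see \cite{HP}.

\begin{lem}\label{lem:standard}
Let $\calF$ be a finite family of rectangles with union $\Omega$.
\begin{enumerate}[(a)]
\item If $m_R\ge0$ and $\sum_{R\subset U}m_R|R|\le\Lambda|U|$ for all measurable $U$, then $\|\sum_Rm_R1_R\|_{L^q}\lesssim_q\Lambda|\Omega|^{1/q}$ for $q\in(1,\infty)$.
\item If $0<\varepsilon<1$ and $|R\setminus Z|\le\varepsilon^2|R|$ for all $R\in\calF$, then $|\Omega\setminus Z|\le2\varepsilon|\Omega|$.
\end{enumerate}
\end{lem}

\begin{proof}
For $h\ge0$, integration over level sets gives $\sum m_R|R|\ave{h}_R\le\Lambda\int_\Omega Mh$, and (a) follows by duality. For (b), let $M^i$ be the dyadic maximal operator in the variable $i$, and $U=\{M^21_{Z\cap\Omega}\ge1-\varepsilon\}$. Then $\Omega\subset\{M^11_U\ge1-\varepsilon\}$. Each $M^i$ has weak $(1,1)$ constant one, so $|Z\cap\Omega|\ge(1-\varepsilon)^2|\Omega|$.
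\end{proof}

For $D\ge2$ let $\Sigma_D$ be the set of scalar weights $\sigma$ with $\ave{\sigma}_R\le D\exp\ave{\log\sigma}_R$ for all $R$. A family $\calS$ is \emph{sparse} if there are sets $E_R\subset R$ with $|E_R|\ge|R|/4$ and $\sum_{R\in\calS}1_{E_R}\le C$. In that case, for $\sigma\in\Sigma_D$,
\begin{equation}\label{eq:sparse}
\sum_{R'\in\calS,\,R'\subset R}\sigma(R')\le D\sum_{R'\in\calS,\,R'\subset R}|R'|\ave{\sigma^{1/2}}_{R'}^2\lesssim D\int M(\sigma^{1/2}1_R)^2\lesssim D\sigma(R).
\end{equation}

\subsection{Families of norms}

Two norms on $\R^d$ are \emph{$t$-equivalent} if each is at most $t$ times the other. Every norm $\|\cdot\|$ has an \emph{Auerbach basis} $\eta_1,\dots,\eta_d$ of unit vectors. It has the property that
\begin{equation}\label{eq:auerbach}
N(\eta)\le\|\eta\|\sum_iN(\eta_i)\qquad\text{for every seminorm }N.
\end{equation}
For $t\ge2$, a ball of radius $t$ has a $t^{-1}$-net of at most $t^C$ points.

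\begin{lem}\label{lem:principal}
Let $t\ge2$. To each $R$ in a finite family $\calF$ attach a norm $N_R$ that is $t$-equivalent to a fixed norm. There is a subfamily $\calF'$, a union of at most $C\log t$ antichains, such that for all $R\in\calF$ and $\eta\in\R^d$ some $R'\in\calF'$ satisfies $R\subset R'$ and $N_R(\eta)\le2^{d+1}N_{R'}(\eta)$.
\end{lem}

\begin{proof}
Go through $\calF$ in order of decreasing measure. Select $R$ unless $N_R\le2^{d+1}\max N_{R'}$, where the maximum is over the selected $R'\supsetneq R$. Let $R_1\supsetneq R_2\supsetneq\cdots$ be selected, and let $V_i$ be the unit ball of $\max_{j\le i}N_{R_j}$. There is $\eta\in V_i\setminus2^{d+1}V_{i+1}$. The sets $k2^{-d-1}\eta+\frac12V_{i+1}$, with $k\in\Z$ and $|k|\le2^d$, are disjoint subsets of $V_i$. Hence $|V_i|\ge2|V_{i+1}|$, and chains in $\calF'$ have length at most $C\log t$. Removing the maximal elements repeatedly splits $\calF'$ into that many antichains.
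\end{proof}

The following lemma expresses the finiteness of the Nagata dimension of the space of ellipsoids, compare \cite{LS}. We give a direct proof.

\begin{lem}\label{lem:classes}
Let $t\ge2$. The norms on $\R^d$ can be divided into classes so that any two norms in one class are $t^C$-equivalent, and the norms $t$-equivalent to any given norm meet at most $C$ classes.
\end{lem}

\begin{proof}
By John's theorem each norm is $\sqrt d$-equivalent to $|U\,\cdot|$ for some upper triangular $U$ with positive diagonal. Let $s=dt^2$ and $T=\operatorname{diag}(s^{-2},s^{-4},\dots,s^{-2d})$. Write
$$
U=\Delta\,TN_0N_1T^{-1}G.
$$
Here $G$ and $\Delta$ are diagonal with entries in $s^{\Z}$ and $[1,s)$ respectively, and $N_0,N_1$ are upper unipotent, $N_0$ with entries in $[0,1]$ and $N_1$ with integer entries. The class of the norm is the pair $(G,N_1)$. If $U$ and $U'$ have the same $G$, then
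$$
N_0N_1(N_1')^{-1}(N_0')^{-1}=T^{-1}\Delta^{-1}U(U')^{-1}\Delta'T.
$$
If also $N_1=N_1'$, this gives $\OpN{U(U')^{-1}}\le s^C$, which is the first claim.

If two norms are $t$-equivalent to the same norm, then $U(U')^{-1}$ and its inverse have norm at most $s$. Comparing diagonals leaves boundedly many choices of $G$. For equal $G$, the right side above has entries bounded by one, since conjugation by $T$ multiplies the entry $(i,j)$ by $s^{-2(j-i)}$. So the integer matrix $N_1(N_1')^{-1}$ is bounded.
\end{proof}

\subsection{Matrix weights}

Fix $W\in\calA_p(\R^{n_1}\times\R^{n_2})$. Then $[W]\ge1$, and we put
$$
B=e+[W],\qquad L=\log B,\qquad D=2d[W]^{p'},\qquad\rho_R(\eta)=\ave{|W^{-1}\eta|^{p'}}_R^{1/p'}.
$$
Constants and powers of $L$ can be absorbed into a factor $B^C$, and $\log B^C\lesssim L$. The stopping argument in part (c) below is of the type used in \cite{Goldberg,IM}.

\begin{lem}\label{lem:W}
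Let $u(z)=W(z)\mathbf e$, where $\mathbf e$ is a unit vector.
\begin{enumerate}[(a)]
\item There are functions $k_R,k_R'$ with $\ave{k_R^p}_R\le[W]^p$ and $\ave{k_R'}_R\le d$ such that
$$
\rho_R(\eta)\le k_R(z)|W(z)^{-1}\eta|,\qquad|W(z)^{-1}\eta|\le k_R'(z)\rho_R(\eta).
$$
In particular $\ave{\rho_R(u)^p}_R\le[W]^p$.
\item A sum of at most $d$ functions $|W^{-1}\eta|^{p'}$, $\eta\ne0$, belongs to $\Sigma_D$.
\item For every rectangle $I\times K$,
$$
\int_{I\times K}\ \sup_{I'\colon x\in I'\subset I}\rho_{I'\times K}(u(z))^p\ud z\lesssim[W]^p|I\times K|.
$$
\item There is $\Lambda=B^C\ge2$ such that for every measurable $U$,
$$
\int_U\ \sup_{R\colon z\in R\subset U}\rho_R(u(z))^p\ud z\le\Lambda|U|.
$$
\end{enumerate}
\end{lem}

\begin{proof}
For (a) take $k_R(z)=\ave{\OpN{W(z)W^{-1}}^{p'}}_R^{1/p'}$ and $k_R'(z)=\sum_i|W(z)^{-1}\eta_i|$, where $(\eta_i)$ is an Auerbach basis of $\rho_R$. Taking the geometric mean over $z\in R$ of the first inequality gives
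\begin{equation}\label{eq:geom}
\rho_R(\eta)\le[W]\exp\ave{\log|W^{-1}\eta|}_R,
\end{equation}
and (b) follows.

For (c) let $(\eta_i)$ be an Auerbach basis of $\rho_{I\times K}$. The maximal $I'\subset I$ with $\rho_{I'\times K}(\eta_i)^{p'}>2d$ for some $i$ cover at most half of $I$. Cubes $I''\subset I$ not contained in one of them satisfy $\rho_{I''\times K}\lesssim\rho_{I\times K}$ by \eqref{eq:auerbach}. Iterating, we get a family of stopping cubes $I'$ with $\sum|I'|\le2|I|$ such that the integrand is at most $C\sum\rho_{I'\times K}(u)^p1_{I'\times K}$. Now use (a).

If $z\in R\subset U$, then \eqref{eq:geom} gives
$$
\rho_R(u(z))\le[W]\ave{\OpN{W(z)W^{-1}}}_R\le[W]\sum_iM_W^s(1_U\mathbf e_i)(z),
$$
where $(\mathbf e_i)$ is the standard basis. So (d) follows from \eqref{eq:V}.
\end{proof}

\section{Main Theorems}

\subsection{Truncated averages and the auxiliary operator}

Let $0\le F\in L^1(\R^n)$ and let $r\ge1$ be an integer. Define
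$$
H_rF(z):=\sup\ave{\min(F,\sigma)}_R,
$$
where the supremum is over all $R\owns z$ and $\sigma\in\Sigma_D$ such that $\ave{\sigma}_R\le2^r\ave{\min(F,\sigma)}_R$. An empty supremum is zero.

\begin{prop}\label{prop:H}
We have $\int H_rF\lesssim Dr^3\log(Dr)\int F$.
\end{prop}

\begin{proof}
Take a finite family $\calF$ of rectangles, and for each $R\in\calF$ a weight $\sigma_R$ admissible in the definition. Put $s_R=\ave{\min(F,\sigma_R)}_R$, $\calF_k=\{R\colon2^k\le s_R<2^{k+1}\}$ and $\Omega_k=\bigcup\{R\colon s_R\ge2^k\}$. By monotone convergence it suffices to estimate $\mathcal I=\sum_k2^k|\Omega_k|$. Note that $\mathcal I\le2\sum_k2^k|\bigcup\calF_k|$.

\step{Step 1: selection.} Keep in $\calF_k$ only those $R$ for which
\begin{equation}\label{eq:higher}
|R\cap\Omega_{k+l}|\le C_12^{-l/4}|R|\qquad\text{for all }l\ge1.
\end{equation}
By \eqref{eq:halo}, the union of the others has measure at most $CC_1^{-2}\sum_l2^{l/2}|\Omega_{k+l}|$. After multiplying by $2^k$ and summing, this is at most $\mathcal I/4$ if $C_1$ is large.

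Next we make the selection of C\'ordoba and Fefferman \cite{CF}. Go through what is left of $\calF_k$ in order of decreasing measure, and select $R$ if the part $E_R$ not covered by earlier selected rectangles has measure at least $|R|/2$. We obtain an antichain, and by \eqref{eq:halo} the measure of the union drops by at most a constant factor. Let $S$ be the sum of the indicators of the selected rectangles. Lemma \ref{lem:standard}(a) gives $\sum|R|\ave{S}_R=\|S\|_{L^2}^2\lesssim\sum|R|$. So the selected rectangles with $\ave{S}_R\le C$ carry half of $\sum|R|$. Call their family $\calS_k$, and let $\calS=\bigcup_k\calS_k$. Then
\begin{equation}\label{eq:selected}
\mathcal I\lesssim\sum_{R\in\calS}s_R|R|,\qquad\sum_{R'\in\calS_k}|R\cap R'|\lesssim|R|\quad(R\in\calS_k).
\end{equation}
The sets $E_R\setminus\Omega_{k+l_0}$, $R\in\calS_k$, with a large constant $l_0$, show that $\calS$ is sparse.

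\step{Step 2: tame points.} Let $R=I\times J\in\calS_k$. For $x\in I$ define
$$
g_R(x)=\#\{R'\in\calS_k\colon R'\supset\{x\}\times J\}+\max\{l\ge0\colon\{x\}\times J\subset\Omega_{k+l}\}.
$$
Define $h_R(y)$ for $y\in J$ in the same way, using $I\times\{y\}$. We claim that $\ave{e^{cg_R}}_I\lesssim1$. For the second term this is \eqref{eq:higher}. If $I'\times J'$ and $I''\times J''$ occur in the first term and $I''\subset I'$, then $J''\supset J'$. So \eqref{eq:selected} gives $\sum_{I''\subset I'}|I''|\lesssim|I'|$, and the John-Nirenberg lemma proves the claim.

Form the stopping cubes of $e^{cg_R}$ in $I$, starting from $I$ and stopping whenever the average more than doubles. The next generation covers at most half of each stopping cube, and averages grow by a bounded factor per generation. Thus every $x\in I$ lies in at least $cg_R(x)$ stopping cubes. Do the same for $h_R$ in $J$. The products of these stopping cubes form a sparse family $\calS_R$.

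For a sparse family $\calS'$, let $\gamma(\calS',R,z)$ be the number of sequences $R_1,\dots,R_r\in\calS'$ with $R\supset R_1\supset\dots\supset R_r\owns z$, repetitions allowed. Applying \eqref{eq:sparse} $r$ times gives
$$
\int_R\gamma(\calS',R,z)\sigma_R(z)\ud z\le(CD)^r\sigma_R(R).
$$
Moreover $\gamma(\calS_R,R,z)\ge(cg_R(x)h_R(y))^r/(r!)^2$. Call $z\in R$ \emph{tame for $R$} if
$$
\gamma(\calS,R,z)\le(C_2D)^r\qquad\text{and}\qquad g_R(x)h_R(y)\le D':=C_2Dr^2.
$$
For large $C_2$, Chebyshev's inequality shows that the other points of $R$ have $\sigma_R$-measure at most $2^{-r-1}\sigma_R(R)\le s_R|R|/2$. Hence $s_R|R|$ is at most twice the integral of $F$ over the tame points of $R$. By \eqref{eq:selected}, it remains to prove that each $z$ is tame for at most $CrD'\log D'$ rectangles.

\step{Step 3: counting.} Fix $z$. Suppose it is tame for $\nu_k$ members of $\calS_k$, and order these by increasing width. The $i$th has $g_R(x)\ge i$ and $h_R(y)\ge\nu_k+1-i$. Call it \emph{central} if both $i$ and $\nu_k+1-i$ are at least $\nu_k/4$. At least $\nu_k/2$ of them are central. Tameness gives $\nu_k\le4\sqrt{D'}$, and $g_R(x),h_R(y)\le4D'/\nu_k$ for central $R$.

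Fix a power of two $\nu\le4\sqrt{D'}$, put $\ell=\lceil4D'/\nu\rceil$, and consider only the levels $k$ with $\nu\le\nu_k<2\nu$. Let $R\in\calS_k$ be central and $z\in R'\in\calS_{k+l}$ with $l\ge\ell$. Then $R'\subset R$. Otherwise $R'$ would contain $\{x\}\times J$ or $I\times\{y\}$, and $g_R(x)$ or $h_R(y)$ would exceed $l$.

Suppose there were levels $k_0<k_1<\dots<k_{2r\ell}$ of this kind. Fix a central $R\in\calS_{k_0}$. For $i=1,\dots,r$ let $R_i$ be any central rectangle from any level $k_j$ with $(2i-1)\ell<j\le2i\ell$. Then $R\supset R_1\supset\dots\supset R_r$, and so
$$
\gamma(\calS,R,z)\ge(\ell\nu/2)^r\ge(2D')^r.
$$
This contradicts tameness. So these levels contribute at most $2r\ell\cdot2\nu\lesssim rD'$ rectangles. There are at most $C\log D'$ values of $\nu$.
\end{proof}

For $q\in(1,\infty)$ define
$$
X_q(R):=\sup\{\ave{F^{1/q}\sigma^{1/q'}}_R^q\colon\sigma\in\Sigma_D,\ \ave{\sigma}_R=1\}\le\ave{F}_R.
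$$

\begin{cor}\label{cor:X}
We have $\int\sup_RX_q(R)1_R\lesssim_qD\log D\int F$.
\end{cor}

\begin{proof}
Let $\sigma\in\Sigma_D$, $\ave{\sigma}_R=1$ and $X=\ave{F^{1/q}\sigma^{1/q'}}_R^q>0$. Looking at the term with $F\le2^kX\sigma<2F$, we see that
$$
F^{1/q}\sigma^{1/q'}\le2\sum_{k\in\Z}(2^kX)^{-1/q'}\min(F,2^kX\sigma).
$$
Hence $X\le2\sum_k2^{-k/q'}b_k$, where $b_k=\ave{\min(F,2^kX\sigma)}_R\le2^kX$. The terms with $k<-k_0(q)$ add up to at most $X/2$. So $b_k\gtrsim_q2^{k/(2q')}X$ for some $k\ge-k_0(q)$. Then $2^kX\sigma$ is admissible on $R$ in the definition of $H_rF$ with $r=k+C(q)\ge1$. It follows that $X\lesssim_q\sum_{r\ge1}2^{-r/(2q')}H_rF$ on $R$. Now apply Proposition \ref{prop:H}.
\end{proof}

Given $f\in L^p(\R^n;\R^d)$, we use from now on the notation
$$
F=|f|^p,\qquad v=W^{-1}f,\qquad N_R(\eta)=\ave{|v\cdot\eta|}_R.
$$
Since $W$ is symmetric,
\begin{equation}\label{eq:point}
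|v\cdot\eta|\le F^{1/p}|W^{-1}\eta|.
\end{equation}
Lemma \ref{lem:W}(b) and Jensen's inequality for the measure $|W^{-1}\eta|^{p'}\ud z$ then give
\begin{equation}\label{eq:NX}
N_R(\eta)\le X_q(R)^{1/p}\rho_R(\eta),\qquad1<q\le p.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:aux}]
Choose a symmetric matrix $V$ with $\rho_R(\eta)\sim|V\eta|$. By Lemma \ref{lem:W}(a),
$$
\OpN{V\calW_R}=\OpN{\calW_RV}\sim\ave{\OpN{WV}^p}_R^{1/p}=\ave{\OpN{VW}^p}_R^{1/p}\lesssim[W].
$$
Hence $\ave{|\calW_Rv|}_R\le\sum_iN_R(\calW_R\mathbf e_i)\lesssim[W]X_p(R)^{1/p}$. Corollary \ref{cor:X} bounds the $p$th power of the operator norm by $C[W]^pD\log D$. Finally, $p+p'=pp'$.
\end{proof}

\subsection{A packing estimate for antichains}

We first describe the setting. Let $\calA$ be a finite antichain with union $\Omega$. Fix a generation of cubes of $\R^{n_2}$, called the \emph{last} one, whose cubes are smaller than every $J$ with $I\times J\in\calA$. In this subsection the cubes $K$ belong to the last or to earlier generations.

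Let $\mu$ be a finite measure on a set $E\subset\Omega$. Each $\zeta=(\zeta_1,\zeta_2)\in E$ is assigned a rectangle $R(\zeta)=I(\zeta)\times J(\zeta)\in\calA$ containing it. Some points $\zeta$ are also assigned a \emph{terminal cube} $K(\zeta)$ with $\zeta_2\in K(\zeta)\subsetneq J(\zeta)$, and then we put $T(\zeta)=I(\zeta)\times K(\zeta)$. All assignments are measurable. We say that $\zeta$ is \emph{alive on $K$} if $\zeta_2\in K\subset J(\zeta)$ and, when the terminal cube exists, $K(\zeta)\subsetneq K$. Put
$$
\tau(I,K)=\frac{\mu\{\zeta\colon I(\zeta)=I,\ \zeta\text{ is alive on }K\}}{|I\times K|}.
$$
Finally, let $\Gamma\ge0$ be locally integrable, let $(E_\theta)_{\theta\in\Theta}$ be at most $B^C$ measurable subsets of $E$, and let $z\mapsto\theta(z)\in\Theta$ be measurable. Put $a_\zeta(z)=\Gamma(z)1_{E_{\theta(z)}}(\zeta)$.

\begin{prop}\label{prop:pack}
Let $2\le\Lambda\le B^C$ and assume the following.
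\begin{enumerate}[(i)]
\item $\mu\{\zeta\colon R(\zeta)\subset U\}\lesssim\Lambda|U|$ for all measurable $U$.
\item $\sum_{I'\subset I}\tau(I',K)|I'|\lesssim|I|$ for all $I$ and $K$.
\item For all $x$ and $K$, at most $B^C$ cubes $I\owns x$ have $\tau(I,K)>0$.
\item $\ave{a_\zeta}_{R(\zeta)}\ge1/2$, and $\ave{a_\zeta}_{T(\zeta)}\le1/16$ whenever $T(\zeta)$ exists.
\end{enumerate}
Then, for every measurable set $O$,
$$
\mu(E)\lesssim|\Omega|+\Lambda^5|O|+L^4\int_\Omega\Gamma_O,
$$
where $\Gamma_O(z)=\sup\ave{\Gamma}_P$ over the rectangles $P$ with $z\in P\subset\Omega$ and $P\not\subset O$.
\end{prop}

\begin{proof}
\step{Step 1: a pointwise bound for $\tau$.} Call $\zeta$ \emph{crowded} if it is alive on some $K$ with $\sum_{I\supset I(\zeta)}\tau(I,K)>C_1L$. By (ii) we have $\tau\lesssim1$. By (iii), the terms smaller than a suitable $B^{-C}$ contribute at most one to this sum. Let $t$ run through the powers of two in $[B^{-C},C]$. Let $\calP_t$ consist of the rectangles $I\times K'$ where, for the given $I$, the cube $K'$ is maximal with $\tau(I,K')>t$. Then $\sum_{P\in\calP_t}t|P|\le\mu(E)$.

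Suppose that $\zeta$ is alive on $K$, that $I\supset I(\zeta)$ and that $\tau(I,K)>t$. Take $I\times K'\in\calP_t$ with $K'\supset K$. Then $K'\subset J$ for some $I\times J\in\calA$, and $J\subset J(\zeta)$ since $\calA$ is an antichain. So $\zeta$ is alive on $K'$. A crowded point therefore satisfies
$$
C_1L\le1+2\sum_tt\,\#\{I\times K'\in\calP_t\colon I\supset I(\zeta),\ \zeta\text{ is alive on }K'\}.
$$
By (ii), the $\mu$-integral of the last sum is at most $C\sum_t\sum_{P\in\calP_t}t|P|\lesssim L\mu(E)$. If $C_1$ is large, the crowded points have measure at most $\mu(E)/2$. We remove them from $E$, which preserves the assumptions. Considering the smallest $I\owns x$ with $\tau(I,K)>0$, we now have
\begin{equation}\label{eq:row}
\sum_{I\owns x}\tau(I,K)\le C_1L\qquad\text{for all }x\text{ and }K.
\end{equation}

\step{Step 2: two small sets.} Let $m_R=\mu\{\zeta\colon R(\zeta)=R\}/|R|$, so that $m_R\lesssim1$ by (ii). Put $S=\sum_{R\in\calA}m_R1_R$ and $O_1=\{MS>\Lambda^2\}$. By (i) and Lemma \ref{lem:standard}(a) with $q=5$, we have $|O_1|\lesssim\Lambda^{-5}|\Omega|$. If $P$ is a rectangle $I\times K$ or a single point, define
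$$
\In_\theta(P)=\int_{\{\zeta\in E_\theta\colon R(\zeta)\supset P\}}\frac{\ud\mu(\zeta)}{|R(\zeta)|},\qquad
\Out_\theta(P)=\int_{\{\zeta\in E_\theta\colon T(\zeta)\supset P\}}\frac{\ud\mu(\zeta)}{|T(\zeta)|}.
$$
Let $O_2$ be the union of the rectangles $P=I\times K$ such that
\begin{equation}\label{eq:over}
\In_\theta(P)>2\Out_\theta(P)+C_2L^2\qquad\text{for some }\theta\in\Theta.
\end{equation}
We claim that $|O_2\setminus O_1|\le\Lambda^{-5}|\Omega|$ if $C_2$ is large.

Fix $x$ and a measurable set $G\subset\{\zeta\colon x\in I(\zeta)\}$. With $\mathrm d\nu=1_G|I(\zeta)|^{-1}\ud\mu$, put
$$
\alpha(K)=\frac{\nu\{J(\zeta)=K\}}{|K|},\quad\beta(K)=\frac{\nu\{K(\zeta)=K\}}{|K|},\quad V(K)=\frac{\nu\{\zeta\text{ alive on }K\}}{|K|}.
$$
The number $V^-(K)=V(K)-\alpha(K)+\beta(K)$ equals $|K|^{-1}\nu\{\zeta_2\in K,\ \zeta\text{ alive on }\widehat K\}$. So the mean of $V^-$ over the children of a cube is the value of $V$ on that cube. By \eqref{eq:row} we can choose $\varepsilon=c/L$ with $\varepsilon V\le1/2$ and $\varepsilon V^-\le1/2$. Since $V-\alpha=V^--\beta\ge0$, and the derivative of $-\log(1-t)$ lies in $[1,2]$ for $t\in[0,1/2]$,
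$$
1-\varepsilon V\le(1-\varepsilon V^-)e^{-\varepsilon(\alpha-2\beta)}.
$$
Let $Y(K)=\sum_{K'\supset K}(\alpha(K')-2\beta(K'))$. It follows that $(1-\varepsilon V(K))e^{\varepsilon Y(K)}$ is a nonnegative dyadic supermartingale. It is at most one on the maximal cubes $J$ with $I\times J\in\calA$ and $x\in I$, and these partition the slice $\Omega_x$. By the maximal inequality, for $t>0$,
\begin{equation}\label{eq:tail}
\Big|\Big\{y\colon\sup_{K\owns y}Y(K)>t\Big\}\Big|\le2e^{-\varepsilon t}|\Omega_x|.
\end{equation}

For $R=I\times J\in\calA$ with $x\in I$, let $s(R)$ be the sum of $m_{R'}$ over the $R'\in\calA$ containing $\{x\}\times J$. We apply \eqref{eq:tail} to the sets
$$
G_{\theta,b}=\{\zeta\in E_\theta\colon x\in I(\zeta),\ s(R(\zeta))>b\},\qquad\theta\in\Theta,\quad b=0,1,\dots,\lceil\Lambda^2\rceil.
$$
Suppose $(x,y)\notin O_1$ lies in a rectangle $P=I\times K$ satisfying \eqref{eq:over}. Let $R$ be the narrowest member of $\calA$ containing $P$, and let $b=\lceil s(R)\rceil$. We have $s(R)\le S(x,y)\le\Lambda^2$. Members $R'\supset\{x\}\times K$ with $s(R')>b$ are wider than $R$, so they contain $P$. The other members containing $P$ satisfy $\sum m_{R'}\le m_R+1\lesssim1$. Thus $Y(K)>C_2L^2-C$ for the set $G_{\theta,b}$. There are at most $B^C$ pairs $(\theta,b)$, so \eqref{eq:tail} and integration in $x$ prove the claim.

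\step{Step 3: subrectangles with a packing condition.} Let $\calO=O\cup O_1\cup O_2$. Call $R\in\calA$ \emph{good} if $|R\cap\calO|\le\Lambda^{-2}|R|$, and let $E'$ be the set of those $\zeta$ for which $R(\zeta)$ is good. By (i) and \eqref{eq:halo},
\begin{equation}\label{eq:notgood}
\mu(E\setminus E')\lesssim\Lambda^5|\calO|\lesssim|\Omega|+\Lambda^5|O|.
\end{equation}
Let $m(P)$ be the sum of $m_R$ over the good $R\supset P$. If $P\not\subset\calO$, then $m(P)\le\ave{S}_P\le\Lambda^2$.

The \emph{pieces} of a good rectangle $R=I\times J$ are the rectangles $Q=I\times K$, where $K\subset J$ is maximal subject to the condition that $I\times K\subset\calO$ or $K$ is of the last generation. They partition $R$. The rectangle $\widehat Q=I\times\widehat K$ is contained in $R$ and not in $\calO$. Give $Q$ the weight
$$
w_Q=\frac{m_R}{1+m(\widehat Q)}.
$$
We claim that for all $x$ and $K_0$,
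\begin{equation}\label{eq:carleson}
\sum_{Q=I\times K\colon x\in I,\ K\subset K_0}w_Q|K|\lesssim L|K_0|.
\end{equation}
Fix $x$ and $K$, and consider the good $R=I\times J\supset\{x\}\times K$ with $I\times K\not\subset\calO$. If they are listed from the widest to the narrowest, the numbers $m(I\times K)$ are the partial sums of the numbers $m_R$. Hence
\begin{equation}\label{eq:telescope}
\sum_R\frac{m_R}{1+m(I\times K)}\le\log(1+\Lambda^2)\lesssim L.
\end{equation}
In \eqref{eq:carleson}, the pieces of rectangles with $J\supsetneq K_0$ satisfy $\widehat Q\subset I\times\widehat K_0$. They contribute at most $CL|K_0|$, by \eqref{eq:telescope} with $K=\widehat K_0$. The pieces of the last generation also contribute at most $CL|K_0|$, by \eqref{eq:telescope} applied to the parent of each last cube in $K_0$.

The remaining pieces lie in $\calO$ and come from rectangles with $J\subset K_0$. They contribute at most $\Lambda^{-2}\sum m_R|J|$, summed over the good $R=I\times J$ with $x\in I$ and $J\subset K_0$. Among these rectangles, take $R$ with $J$ maximal. All others with $J'\subset J$ have $I'\supset I$, so that $\sum_{J'\subset J}m_{R'}|J'|\le\ave{S}_R|J|\le\Lambda^2|J|$. The contribution is thus at most $|K_0|$, and \eqref{eq:carleson} is proved.

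On $Q$ we have $\ave{\Gamma}_Q\lesssim\ave{\Gamma}_{\widehat Q}\le\Gamma_O$. The one-parameter Carleson embedding on each slice therefore gives
\begin{equation}\label{eq:embed}
\sum_Qw_Q\int_Q\Gamma\lesssim L\int_\Omega\Gamma_O.
\end{equation}

\step{Step 4: a pointwise estimate.} We show that for all $z$ and $\theta$,
\begin{equation}\label{eq:key}
\int_{E'\cap E_\theta}\frac{1_{R(\zeta)}(z)}{|R(\zeta)|}\ud\mu(\zeta)\le2\Out_\theta(z)+CL^3\sum_Qw_Q1_Q(z).
\end{equation}
Divide the good rectangles containing $z$ into groups as follows. Let $R_i=I_i\times J_i$ be the narrowest one not yet in a group, and let $Q_i=I_i\times K_i$ be its piece containing $z$. The $i$th group consists of the good rectangles containing $\widehat Q_i$. The groups are consecutive in the order by width. Put $\kappa_i=m(\widehat Q_i)\le\Lambda^2$, and $\kappa_i=0$ after the last group.

If $j>i$, then $J_j\subsetneq\widehat K_i$. So no member of $\calA$ contains both $\widehat Q_i$ and $\widehat Q_j$, since it would strictly contain $R_j$. Consequently $\sum_i\Out_\theta(\widehat Q_i)\le\Out_\theta(z)$. The $i$th group contributes at most $\min(\kappa_i,\In_\theta(\widehat Q_i))$ to the left side of \eqref{eq:key}, and $\widehat Q_i\not\subset O_2$. The left side is thus at most
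$$
2\Out_\theta(z)+CL^2\sum_i\min(\kappa_i,1).
$$

Let $R$ be in the $i$th group, and let $Q=I\times K$ be its piece containing $z$. If there is a next group, then $R_{i+1}$ is wider than $R$, and so $K_{i+1}\subset K$. Hence a good rectangle containing $\widehat Q$ lies in group $i$ or $i+1$. This gives
$$
\sum_Qw_Q1_Q(z)\ge\sum_i\frac{\kappa_i}{1+\kappa_i+\kappa_{i+1}}.
$$
Call $i$ \emph{rising} if $\kappa_{i+1}>2(1+\kappa_i)$. If $i$ is not rising, the $i$th term is at least $\min(\kappa_i,1)/6$. A run of rising indices has length at most $CL$, and it is followed by an index which is not rising and has $\kappa_i\ge1$. So $\sum_i\min(\kappa_i,1)\lesssim L\sum_Qw_Q1_Q(z)$, which proves \eqref{eq:key}.

To finish, take $\theta=\theta(z)$ in \eqref{eq:key}, multiply by $\Gamma(z)$ and integrate. By Fubini's theorem, (iv) and \eqref{eq:embed},
$$
\frac12\mu(E')\le\frac18\mu(E)+CL^4\int_\Omega\Gamma_O.
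$$
Together with \eqref{eq:notgood} this proves the proposition.
\end{proof}

\subsection{The Christ-Goldberg maximal operator}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have $|W(\zeta)v|\le\sum_i|v\cdot W(\zeta)\mathbf e_i|$. Fix $i$ and put $u(\zeta)=W(\zeta)\mathbf e_i$. Fix also a finite family $\calF$ of rectangles. On its union let
$$
\lambda(\zeta)=\max_{\zeta\in R\in\calF}N_R(u(\zeta)),
$$
and let $R_0(\zeta)$ attain the maximum. By monotone convergence it suffices to show that
\begin{equation}\label{eq:goal}
\int\lambda^p\lesssim[W]^pDL^{p+11}\int F.
\end{equation}
All choices below are among countably many alternatives, and are made measurably by taking the first admissible one. We often omit the argument $\zeta$.

Let $q'=2p'$ and $X_R=X_q(R)$, and take $\Lambda$ from Lemma \ref{lem:W}(d). Applying that estimate to the level sets of $\sup_RX_R1_R$, and then Corollary \ref{cor:X}, we get
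$$
\Lambda^{-1}\int X_{R_0}\rho_{R_0}(u)^p\le\int\sup_RX_R1_R\lesssim DL\int F.
$$
So we need only consider the points where
\begin{equation}\label{eq:relevant}
\lambda^p>\Lambda^{-1}X_{R_0}\rho_{R_0}(u)^p.
\end{equation}
There $X_{R_0}>0$ by \eqref{eq:NX}.

\step{Step 1: reduction to antichains.} By Lemma \ref{lem:W}(a) there is $t_0=B^C$ such that, for each $R$, the norm $|W(z)^{-1}\cdot|$ is $t_0$-equivalent to $\rho_R$ for all $z\in R$ outside a set of measure $\Lambda^{-10}|R|$. Apply Lemma \ref{lem:classes} with $t=t_0$. For a class $\calC$, let $Z_\calC$ be the set of $z$ for which $|W(z)^{-1}\cdot|$ is $t_0$-equivalent to some $\rho_R\in\calC$ with $R\in\calF$. Then
\begin{equation}\label{eq:Z}
\sum_\calC1_{Z_\calC}\lesssim1,\qquad|R\setminus Z_\calC|\le\Lambda^{-10}|R|\quad(R\in\calF,\ \rho_R\in\calC).
\end{equation}

Fix $\calC$ and $\xi_0\in2^\Z$. Let $\calF_0$ be the family of $R\in\calF$ with $\rho_R\in\calC$ and $\xi_0\le X_R<2\xi_0$, and consider the points with $R_0(\zeta)\in\calF_0$. The norms $X_R^{1/p}\rho_R$, $R\in\calF_0$, are $B^C$-equivalent to one another. Let $\|\cdot\|$ be one of them. By \eqref{eq:NX} and \eqref{eq:relevant},
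$$
N_R\le B^C\|\cdot\|\quad(R\in\calF_0),\qquad\|u\|\le B^C\lambda.
$$
Apply Lemma \ref{lem:principal} to the norms $N_R+\varepsilon\|\cdot\|$, where $\varepsilon=B^{-C}$ is so small that $\varepsilon\|u\|\le2^{-d-2}\lambda$. We obtain at most $CL$ antichains in $\calF_0$. To each $\zeta$ we assign one of them, $\calA(\zeta)$, which has a member $R\owns\zeta$ with $N_R(u)\ge4c_0\lambda$. Here $c_0=2^{-d-4}$.

Using a net of at most $B^C$ vectors, choose a net point $\eta(\zeta)$ with $N_R(u/\lambda-\eta(\zeta))\le c_0$ for all $R\in\calF_0$. Let $R(\zeta)$ be the \emph{widest} member of $\calA(\zeta)$ which contains $\zeta$ and satisfies $N_R(\eta(\zeta))\ge2c_0$. Such a member exists, and for $R=R(\zeta)$ we have
\begin{equation}\label{eq:chosen}
N_R(u)\ge c_0\lambda\ge B^{-C}X_R^{1/p}\rho_R(u).
\end{equation}

\step{Step 2: choice of a level.} With $R=R(\zeta)$ and $u=u(\zeta)$, write
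$$
N_R(u)=\int_0^\infty\Phi(t)\ud t,\qquad\Phi(t)=\ave{F1_{\{|v\cdot u|>tF\}}}_R.
$$
By \eqref{eq:point}, on the set in question $F\le t^{-p'}|W^{-1}u|^{p'}$. Using this for all of $F$, or only for the factor $F^{1/q'}$, gives
$$
\Phi(t)\le X_R\min\big((t/t_1)^{-p'},(t/t_1)^{-1/2}\big),\qquad t_1=X_R^{-1/p'}\rho_R(u).
$$
Note that $t_1X_R=X_R^{1/p}\rho_R(u)$. By \eqref{eq:chosen}, half of the integral comes from $B^{-C}\le t/t_1\le B^C$. So some $t$ in this range satisfies $t\Phi(t)\ge2\lambda'$, where $\lambda'=c_1\lambda/L$ and $c_1>0$ is a fixed constant. Take $\xi\in2^\Z$ with $\lambda'/t\le\xi<2\lambda'/t$, and put $\omega=\omega(\zeta)=u/\lambda'$. We have found $\xi=\xi(\zeta)$ such that
\begin{equation}\label{eq:level}
\ave{F1_{\{\xi|v\cdot\omega|>F\}}}_{R(\zeta)}\ge\xi,\qquad B^{-C}\le\xi/\xi_0\le B^C,\qquad\|\omega\|\le B^C.
\end{equation}
The bounds for $\xi$ follow from \eqref{eq:NX} and \eqref{eq:chosen}.

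\step{Step 3: the assumptions of Proposition \ref{prop:pack}.} Fix $\calC$, $\xi_0$, $\calA$ and $\xi$, and let $E$ be the set of points to which these were assigned. Delete from $\calA$ the rectangles not of the form $R(\zeta)$ with $\zeta\in E$. Let $\Omega$ be the union of the rest, and write $Z=Z_\calC$. On $E$ define
$$
\mathrm d\mu=[W]^{-p}\xi^{-1}(\lambda')^p\ud\zeta.
$$
By \eqref{eq:point}, every rectangle $P$ satisfies
\begin{equation}\label{eq:drop}
\xi^{-1}\ave{F1_{\{2\xi|v\cdot\omega|>F\}}}_P\le\big(2\xi^{1/p}\rho_P(\omega)\big)^{p'}.
\end{equation}
Fix a last generation. Let $K(\zeta)$ be the largest cube $K$ of the last or an earlier generation with $\zeta_2\in K\subset J(\zeta)$ and $\xi^{1/p}\rho_{I(\zeta)\times K}(\omega)\le1/32$, if there is one. By \eqref{eq:level} and \eqref{eq:drop} it is not $J(\zeta)$. If $\zeta$ is alive on $K$, then
$$
\xi^{-1}(\lambda')^p\le32^p\rho_{I(\zeta)\times K}(u(\zeta))^p.
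$$
Assumptions (i) and (ii) now follow from parts (d) and (c) of Lemma \ref{lem:W}.

Suppose $\zeta,\zeta'\in E$ are both alive on $K$, and $I(\zeta)\subsetneq I(\zeta')$. Then $R(\zeta')$ contains $\zeta$ and is wider than $R(\zeta)$. The choice of $R(\zeta)$ forces $\eta(\zeta)\ne\eta(\zeta')$. This gives (iii).

For (iv), put $\varphi=\xi v/F$ where $F>0$, and $\varphi=0$ elsewhere. Let $\|\cdot\|_*$ be the dual norm of $\|\cdot\|$, let $(\eta_j)$ be an Auerbach basis of $\|\cdot\|$, and set
$$
\sigma_0=\xi^{p'-1}\sum_j|W^{-1}\eta_j|^{p'}\in\Sigma_D.
$$
By \eqref{eq:auerbach} and \eqref{eq:point},
\begin{equation}\label{eq:phi}
\|\varphi\|_*^{p'}F/\xi\lesssim\sigma_0.
\end{equation}
Call a rectangle $P$ \emph{typical} if $|P\cap Z|\ge|P|/2$. The members of $\calA$ are typical by \eqref{eq:Z}. A typical $P$ contains a point $z\in Z$ with $k_P(z)\le2[W]$. So Lemma \ref{lem:W}(a) gives $\xi^{1/p}\rho_P\le B^C\|\cdot\|$, and therefore
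\begin{equation}\label{eq:typical}
\ave{\sigma_0}_P\le B^C\qquad\text{for typical }P.
\end{equation}
By \eqref{eq:level}, \eqref{eq:phi} and \eqref{eq:typical}, there is $t_2=B^C$ such that $\|\omega\|\le t_2$ on $E$ and $\ave{F1_{\{\|\varphi\|_*>t_2\}}}_R\le\xi/2$ for all $R\in\calA$. Define
$$
\Gamma=\xi^{-1}F1_{\{1/t_2\le\|\varphi\|_*\le t_2\}}.
$$
Let $\Theta$ be a $(4t_2)^{-1}$-net, with at most $B^C$ points, of the ball $\|\theta\|_*\le t_2$. Let $\theta(z)\in\Theta$ be a point nearest to $\varphi(z)$, and put $E_\theta=\{\zeta\in E\colon|\theta\cdot\omega(\zeta)|>3/4\}$. Then
$$
\Gamma1_{\{|\varphi\cdot\omega(\zeta)|>1\}}\le a_\zeta\le\xi^{-1}F1_{\{|\varphi\cdot\omega(\zeta)|>1/2\}}.
$$
Since $|\varphi\cdot\omega|>1$ implies $\|\varphi\|_*\ge1/t_2$, the first half of (iv) follows from \eqref{eq:level} and the choice of $t_2$. The second half follows from \eqref{eq:drop}.

\step{Step 4: summation.} By \eqref{eq:phi} we have $\xi\Gamma\le\min(F,Ct_2^{p'}\xi\sigma_0)$. In view of \eqref{eq:typical} there is an integer $r\lesssim L$, independent of $\calC,\xi_0,\calA,\xi$, such that $H_rF\ge\xi\ave{\Gamma}_P$ on every typical $P$ with $\ave{\Gamma}_P\ge1/2$. For $s\ge1/2$ let $U_s$ be the union of the typical $P\subset\Omega$ with $\ave{\Gamma}_P\ge s$. Then $U_{1/2}=\Omega$, and \eqref{eq:halo} gives
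$$
|U_s|\lesssim|U_s\cap Z|\le|Z\cap\{H_rF\ge s\xi\}|.
$$

We apply Proposition \ref{prop:pack} with
$$
O=U_{\Lambda^5}\cup\{M1_{\Omega\setminus Z}>1/2\}.
$$
By \eqref{eq:Z}, Lemma \ref{lem:standard}(b) and \eqref{eq:halo}, we have $\Lambda^5|O|\lesssim\Lambda^5|U_{\Lambda^5}|+|\Omega|$. A rectangle $P\subset\Omega$ not contained in $O$ is typical and has $\ave{\Gamma}_P<\Lambda^5$. Hence $\int_\Omega\Gamma_O\le|\Omega|+\int_{1/2}^{\Lambda^5}|U_s|\ud s$, and we conclude that
$$
\int_E(\lambda')^p\lesssim[W]^pL^4\,\xi\int_{1/4}^{\Lambda^5}|Z_\calC\cap\{H_rF\ge s\xi\}|\ud s.
$$
For given $\calC$ and $\xi$ there are at most $CL$ values of $\xi_0$, each with at most $CL$ antichains. The sets $Z_\calC$ have bounded overlap, and $\sum_{\xi\in2^\Z}s\xi|\{H_rF\ge s\xi\}|\le2\int H_rF$. Summing everything and using Proposition \ref{prop:H}, we obtain, on the set where \eqref{eq:relevant} holds,
$$
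\int(\lambda')^p\lesssim[W]^pL^6\int_{1/4}^{\Lambda^5}\frac{\ud s}s\int H_rF\lesssim[W]^pL^7\cdot DL^4\int F.
$$
Since $\lambda=L\lambda'/c_1$, this proves \eqref{eq:goal}.
\end{proof}

\subsection{The lower bound}\label{sec:lower}

The example below uses the hyperbolic region of \cite{Lerner}. In place of the recurrence used there, we take an infimum of product weights. Rectangles are no longer assumed to be dyadic.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $N$ be large, $\phi(x)=\max(1,|x|^{n_1})$ and $\psi(y)=\max(1,|y|^{n_2})$. For $0<a\le1$ the power weight $|x|^{n_1(a-1)}$ has $A_1$ constant at most $C/a$. The same then holds for $\phi^{a-1}$, its minimum with $1$, and likewise for $\psi^{a-1}$. Define
$$
\sigma_1=\inf_{1/N\le a\le1}\phi^{a-1}\psi^{1/(Na)-1},\qquad\sigma=1_G+\sigma_1/N,
$$
where $G=\{|x|\le1,\ |y|\le1\}$. Let $z\in R$. Each function in the infimum has average over $R$ at most $CN$ times its value at $z$. Hence $\ave{\sigma_1}_R\lesssim N\sigma_1(z)$. Also $\ave{1_G}_R\lesssim(\phi(x)\psi(y))^{-1}\le\sigma_1(z)$. It follows that $\ave{\sigma}_R\lesssim N\sigma(z)$. So $W=\sigma^{-1/p'}\mathrm{Id}$ satisfies $[W]^{p'}\lesssim N$.

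Let $f=1_GW\mathbf e_1$. Since $\sigma\ge1$ on $G$, we have $\|f\|_{L^p}\lesssim1$. Write $s_1=\log\phi(x)$ and $s_2=\log\psi(y)$, and consider the points with $s_1,s_2\ge1$ and $s_1s_2\le N$. The choice $a=1/s_1$ shows that $\sigma(z)\le e^2(N\phi(x)\psi(y))^{-1}$ there. Using the rectangle $R=[-2|x|,2|x|]^{n_1}\times[-2|y|,2|y|]^{n_2}$, we get
$$
M_W^sf(z)\gtrsim\frac{\sigma(z)^{-1/p'}}{\phi(x)\psi(y)}\gtrsim N^{1/p'}(\phi(x)\psi(y))^{-1/p}.
$$
The same holds for $\widetilde M_W^sf(z)$. Indeed, $\sigma$ is nonincreasing in $|x|$ and $|y|$, so $\sigma\le\sigma(z)$ on a fixed proportion of $R$. In polar coordinates the measure $(\phi\psi)^{-1}\ud z$ is a constant times $\mathrm ds_1\ud s_2$. The $p$th powers of both maximal functions therefore have integral at least
$$
cN^{p-1}|\{(s_1,s_2)\colon s_1,s_2\ge1,\ s_1s_2\le N\}|\gtrsim N^p\log N.
$$
Take $N=ct^{p'}$.
\end{proof}

\subsection{More parameters}

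As in \cite{OR}, a bi-parameter estimate can be applied to the variables in pairs. Let $M^{(k)}$ be the scalar maximal operator over products of $k$ cubes in $\R^{n_1}\times\dots\times\R^{n_k}$, and let $[w]_{A_p}$ be the characteristic over these products.

\begin{cor}\label{cor:k}
Let $k\ge2$ and $p\in(1,\infty)$. Then
$$
\|M^{(k)}\|_{L^p(w)\to L^p(w)}\le C\,[w]_{A_p}^{\lceil k/2\rceil/(p-1)}\big(\log(e+[w]_{A_p})\big)^{\lfloor k/2\rfloor(1+11/p)},
$$
where $C$ depends only on $p,n_1,\dots,n_k$.
\end{cor}

\begin{proof}
The operator $M^{(k)}$ is dominated by a composition of $\lfloor k/2\rfloor$ bi-parameter maximal operators and, for odd $k$, one Hardy-Littlewood operator. By Lebesgue's differentiation theorem, almost every slice of $w$ has characteristic at most $[w]_{A_p}$. On the slices apply Theorem \ref{thm:main} with $d=1$ to the bi-parameter operators, and Buckley's bound $C[w]_{A_p}^{1/(p-1)}$ to the remaining one.
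\end{proof}

The exponent obtained in \cite{OR} is $\big(k-\lfloor k/2\rfloor/(2p)\big)/(p-1)$, which is larger for every $k\ge2$ and every $p$. We leave open whether the optimal exponent is $1/(p-1)$ when $k\ge3$.

\end{document}
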